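\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Philosophy}[Theorem]{Philosophy}
\numberwithin{equation}{section}
\newcommand{\ms}{\mathscr}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Aone}{\mathbf{A}^1}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\HH}{\mathrm{H}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\PGL}{PGL}

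\title{Global Murphy's Law for the stack of stable varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the connected components of the moduli stack of stable varieties in characteristic zero: they are exactly the connected projective Deligne--Mumford stacks over $\QQ$. The identification is an isomorphism of stacks, so it prescribes the automorphism groups, residual gerbes, singularities and global geometry simultaneously. This is a converse to the existence and projectivity theorem for the Koll\'ar--Shepherd-Barron moduli space. The proof rests on two observations. A projective stack can be recovered from the maps of a projective space into a single projective scheme, and a boundary divisor of any weight can be replaced by a degeneration of a rigid variety.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

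\section{Introduction}\label{sec:intro}

In 1962, Mumford \cite{Mu} found a family of smooth curves of degree $14$ and genus $24$ in $\PP^3$ along which the Hilbert scheme is nowhere reduced. Ten years later, Shimura \cite{Sh} found complex curves which are isomorphic to their conjugates and yet have no real model. The first example concerns the local rings of a moduli stack, and the second concerns its residual gerbes.

Each is now known to be a case of a universality theorem. Vakil \cite{Va} showed that, up to smooth factors, every singularity of finite type over $\ZZ$ appears in many natural moduli spaces. Bragg and Lieblich \cite{BL} showed that every Deligne--Mumford gerbe over a finitely generated field is a residual gerbe of the stack of curves, and of the stack of canonically polarized manifolds.

These theorems describe a moduli stack at one point. They do not say how stabilizers can act on deformation spaces, how they can jump, or how the local pieces can fit together. The question behind them is which stacks \emph{are} moduli stacks. In this paper we answer it for the stack of stable varieties, the analogue of $\overline{\ms M}_g$ in arbitrary dimension. The general theory says that its connected components are projective Deligne--Mumford stacks. We show that there is no further restriction.

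\subsection*{Notational convention}
All schemes and stacks are over $\QQ$. We write $\PP(V)$ for the space of lines in $V$. An \emph{Artin ring} is a local Artinian $\CC$-algebra $A$ with residue field $\CC$, and deformations are understood to be flat.

\subsection{Statement of the main results}

A \emph{stable variety} is a connected projective variety with semi-log canonical singularities and ample canonical class. A family of stable varieties is a flat projective morphism $X\to S$ with stable geometric fibers, such that all the reflexive powers $\omega_{X/S}^{[j]}$ are flat over $S$ and commute with base change. Let
\[
\ms M=\bigsqcup_{n,v}\ms M_{n,v}
\]
be the stack of such families, decomposed by dimension and volume. Each $\ms M_{n,v}$ is a proper Deligne--Mumford stack over $\QQ$ with projective coarse moduli space. We refer to \cite{Ko} for this theorem, whose boundedness and projectivity parts are due to \cite{HMX} and \cite{Fu,KP}.

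A vector bundle on a stack is \emph{faithful} if every geometric stabilizer acts faithfully on the corresponding fiber. The following definition agrees with that of Kresch \cite[\S5]{Kr}.

\begin{Definition}
A Deligne--Mumford stack over a field of characteristic zero is \emph{projective} if it is proper, has projective coarse moduli space, and carries a faithful vector bundle.
\end{Definition}

Such a stack may be reducible and nonreduced, and its generic stabilizers may be nontrivial. Our main result is the following global form of Murphy's Law.

\begin{Theorem}\label{thm:main}
A stack $\ms X$ over $\QQ$ is isomorphic to a connected component of $\ms M$ if and only if it is a connected projective Deligne--Mumford stack. The component may be chosen so that all the varieties it parameterizes are normal with klt singularities.
\end{Theorem}

The proof constructs a family of stable varieties over $\ms X$ in three steps. In \S\ref{sec:maps} we identify $\ms X$ with a moduli stack of maps from $\PP^n$ to a projective scheme. In \S\ref{sec:marked} we encode such a map by a smooth rational variety with marked divisors, which can be weighted so as to form a stable pair. In \S\ref{sec:boundary} we turn the pair into a stable variety without boundary. None of the steps changes isomorphisms or infinitesimal deformations.

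\begin{Philosophy}
The stabilizers of $\ms X$ cannot in general be imposed by symmetry, since $\ms X$ need not be the quotient of a scheme by a finite group. Instead we store them in the quotient singularities of a scheme, from which maps of projective space recover them. The last step also uses a map to a fixed target. A Cartier divisor is a morphism to $[\Aone/\Gm]$, and so can be traded for the pullback of a $\Gm$-equivariant degeneration of varieties.
\end{Philosophy}

\begin{Remark}
Singular varieties are unavoidable in Theorem \ref{thm:main}, because a family of canonically polarized manifolds over $\PP^1$ is isotrivial \cite{Kov}. The varieties we construct are uniruled, and all the complex varieties in one of our components are birational to each other.
\end{Remark}

\begin{Remark}
The dimension of our varieties depends on $\ms X$, and we do not determine which stacks occur in a fixed dimension. We also work only in characteristic zero, where the general theory of $\ms M$ is available. In particular, Theorem \ref{thm:main} does not imply the results of \cite{BL} on curves or those of \cite{Va} on smooth surfaces.
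\end{Remark}

\subsection{Consequences of Global Murphy's Law}\label{ssec:consequences}

Over the complex numbers, the only additional condition is the field of definition.

\begin{Corollary}\label{cor:complex}
The connected components of $\ms M_{\CC}$ are, up to isomorphism, exactly the base changes of the connected projective Deligne--Mumford stacks over $\overline{\QQ}$.
\end{Corollary}

The gerbes in \cite{BL} occur at special points of the moduli of curves. For stable varieties, each of them is the obstruction to descent for the \emph{generic} member of a component.

\begin{Corollary}\label{cor:gerbes}
Let $\ms G$ be a Deligne--Mumford gerbe with finite inertia over a finitely generated extension of $\QQ$. There is an integral connected component of $\ms M$ whose generic point has residual gerbe $\ms G$.
\end{Corollary}

One can also prescribe a singularity and a group acting on it at the same time, with no smooth factors. The action need not be faithful.

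\begin{Corollary}\label{cor:local}
Let a finite group $G$ act on an affine scheme $Z$ of finite type over $\overline{\QQ}$, fixing a closed point $z$. There is a stable variety $X$ over $\overline{\QQ}$ with $\Aut(X)\cong G$ whose universal deformation ring is $G$-equivariantly isomorphic to $\widehat{\OO}_{Z,z}$.
\end{Corollary}

\subsection{Some explicit examples}

\begin{Example}
Every weighted projective stack is a component of $\ms M$. This includes the stacky line $\ms P(1,2)$, which has no finite \'etale cover by a scheme. More generally, a connected smooth proper Deligne--Mumford stack with projective coarse space is projective \cite[Theorem 4.4]{Kr}, and hence is a component. Examples are the stacks $\overline{\ms M}_{g,n}$ and all gerbes with finite inertia over smooth projective varieties.
\end{Example}

\begin{Example}
Let $\ZZ/4$ act on $\QQ(i)$ through its quotient of order $2$. The gerbe $[\Spec\QQ(i)/(\ZZ/4)]$ has no real point. The corresponding component of $\ms M$ consists of one rigid variety, which has two automorphisms and field of moduli $\QQ$ but no real model.
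\end{Example}

\begin{Example}
The last step of the proof alone already produces projective spaces. Fix $N+2$ hyperplanes in general position in $\PP^N$, each of weight $1-\frac1{N+3}$, and let one more hyperplane, of weight $\frac{1}{2(N+3)}$, vary freely. Every resulting pair is klt with ample log canonical class. Theorem \ref{thm:boundary} turns this family into a component of $\ms M$ isomorphic to the dual projective space.
\end{Example}

\subsection{Organization of this paper}

The three steps of the construction occupy \S\S\ref{sec:maps}--\ref{sec:boundary}. In \S\ref{sec:proofs} we combine them to prove the results stated above. Appendix \ref{sec:appendix} records three standard facts of deformation theory.

\subsection{Earlier work and sources of the methods}

The closest earlier results are those of \cite{BL} and \cite{Va}. For a global universality theorem in linear algebra, see Reineke \cite{Re}. Components of $\ms M$ containing products are described in \cite{BHPS}.

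The use of a projective bundle with small stacky locus comes from \cite[\S3]{BL}, where it extends a construction of Serre. Encoding equations by incidences, and incidences by blowups, follows von Staudt, Mn\"ev \cite{Mn} and Vakil. Our treatment of logarithmic forms on an arrangement follows Hacking, Keel and Tevelev \cite{HKT}. The principle that a quotient which is free in codimension two remembers the group action under deformation is due to Schlessinger \cite{Sc}. The construction of \S\ref{sec:boundary} plays the role that abelian covers play in \cite{FP,Va}. Such covers bring extra automorphisms and allow only weights of the form $1-1/m$, and we need to avoid both restrictions.

\section{Projective stacks as spaces of maps}\label{sec:maps}

\subsection{Tight morphisms}

Let $\ms X$ be a stack, not necessarily algebraic. For $z\in\ms X(\CC)$ and an Artin ring $A$, let $\Def_z(A)$ be the set of isomorphism classes of objects of $\ms X(A)$ equipped with an identification of their reduction with $z$.

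\begin{Definition}
A morphism of stacks $\xi:\ms X\to\ms X'$ is \emph{tight} if
\begin{enumerate}
\item $\ms X(\CC)\to\ms X'(\CC)$ is fully faithful, and
\item $\Def_z(A)\to\Def_{\xi(z)}(A)$ is bijective for all $z$ and $A$.
\end{enumerate}
\end{Definition}

A composition of tight morphisms is tight. If $\xi$ is fully faithful on $A$-points for every Artin ring $A$, then only the surjectivity in (2) remains to be checked. A tight morphism between separated Deligne--Mumford stacks locally of finite type is an open immersion (Lemma \ref{lem:open}).

\subsection{A projective bundle and its coarse space}\label{ssec:bundle}

Let $\ms X$ be a connected projective Deligne--Mumford stack over $\QQ$. Choose a nonzero faithful vector bundle $\ms E_0$ on it, and put
\[
\ms E=(\OO\oplus\ms E_0)^{\oplus2},\qquad \ms P=\PP(\ms E),\qquad n=\operatorname{rk}\ms E-1.
\]
For an object $z$ of $\ms X$, write $P_z=\PP(z^*\ms E)$. At a geometric point $z$, a nontrivial element of the stabilizer has at least two eigenvalues on $\OO\oplus\ms E_0$. The stabilizer therefore acts freely on $P_z$ outside a closed subset of codimension at least $2$.

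Let $\ms P\to T$ be the coarse moduli space. Some power of $\OO_{\ms P}(1)$ descends to $T$. It is relatively ample over the coarse space of $\ms X$, because the fibers are finitely covered by the spaces $P_z$. Thus $T$ is a projective scheme. Choose an embedding
\[
T\subset\PP(W),\qquad \dim W=N+1.
\]
Each map $\varphi_z:P_z\to T$ pulls $\OO_T(1)$ back to $\OO(d)$, for an integer $d>0$ independent of $z$. After a Veronese re-embedding we may assume that
\begin{equation}\label{eq:embedding}
d>2n+2,\qquad\text{and $T$ is cut out as a scheme by quadrics.}
\end{equation}

Let $\ms H$ be the stack whose objects over $S$ are pairs $(P,\varphi)$, where $P\to S$ is smooth and proper with geometric fibers $\PP^n$, and $\varphi:P\to T$ is a morphism such that $\varphi^*\OO_T(1)$ has degree $d$ on the fibers.

\begin{Proposition}\label{prop:maps}
The morphism $\ms X\to\ms H$ given by $z\mapsto(P_z,\varphi_z)$ is tight.
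\end{Proposition}

\begin{proof}
The open substack $\ms P^\circ\subset\ms P$ with trivial stabilizers maps isomorphically onto an open subscheme $T^\circ\subset T$. For $(P,\varphi)$ in $\ms H$, write $P^\circ=\varphi^{-1}(T^\circ)$. If $(P,\varphi)$ is defined over $A$ and its reduction comes from $\ms X$, then $P\setminus P^\circ$ has codimension at least $2$. Hence $\OO_P$ is the pushforward of $\OO_{P^\circ}$, and in particular
\begin{equation}\label{eq:functions}
\HH^0(P^\circ,\OO)=A.
\end{equation}

Let $z,z'\in\ms X(A)$, and let $g:P_z\to P_{z'}$ be an $A$-isomorphism over $T$. The two resulting maps $P_z^\circ\to\ms P$ land in the scheme $\ms P^\circ$ and agree, so there is a unique $2$-isomorphism between them. By the definition of $\ms P$, this is an isomorphism $\gamma$ between the pullbacks of $z$ and $z'$ to $P_z^\circ$ which carries the tautological section of the projective bundle to the section given by $g$. The scheme $\operatorname{Isom}(z,z')$ is finite over $A$, so by \eqref{eq:functions} $\gamma$ comes from a unique isomorphism $z\to z'$ over $A$. This isomorphism induces $g$ on $P_z^\circ$, and hence on $P_z$. We have proved full faithfulness on $A$-points.

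Now let $(P,\varphi)$ be a deformation over $A$ of $(P_z,\varphi_z)$, where $z\in\ms X(\CC)$. The composition
\[
P^\circ\longrightarrow T^\circ=\ms P^\circ\longrightarrow\ms X
\]
reduces to the constant map $z$. It therefore lifts to an affine \'etale chart of $\ms X$ around $z$, and by \eqref{eq:functions} it factors through a deformation $z_A\in\ms X(A)$ of $z$. The map $P^\circ\to\ms P$ then gives an $A$-morphism $P^\circ\to P_{z_A}^\circ$ reducing to the identity. By flatness this is an isomorphism. Pushing forward structure sheaves extends it to an isomorphism $P\to P_{z_A}$. The extension commutes with the maps to $T$, because $P^\circ$ is schematically dense.
\end{proof}

\section{Marked varieties over stacks}\label{sec:marked}

\begin{Definition}
A \emph{marked variety} over $S$ is a smooth projective morphism $Y\to S$ with geometrically connected fibers, together with an ordered list $D=(D_1,\dots,D_s)$ of relative effective Cartier divisors. We write $\ms N$ for the stack of marked varieties.

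Let $c\in(\QQ\cap(0,1))^s$. A marked variety is \emph{$c$-stable} if, on every geometric fiber, $(Y,\sum c_iD_i)$ is klt and $K_Y+\sum c_iD_i$ is ample.
\end{Definition}

The $D_i$ may be singular or nonreduced, and may share components. For fixed $c$, both the klt condition and the ampleness condition are open on the base \cite[Theorem 1.2.17 and \S9.5]{La}. The goal of this section is the following result.

\begin{Theorem}\label{thm:marked}
Let $\ms X$ be a connected projective Deligne--Mumford stack over $\QQ$. There is a tight morphism $\ms X\to\ms N$ for which the corresponding family is $c$-stable for some $c$.
\end{Theorem}

We first construct a rigid marked variety which remembers finitely many prescribed rational linear subspaces. These subspaces will store the equations of $T$.

\subsection{A rigid arrangement}\label{ssec:arrangement}

Fix $m\geqslant2$ and $M\geqslant1$. Let $\ms A$ be the arrangement of all hyperplanes $\sum a_ix_i=0$ in $\PP^m$ with $a_i\in\ZZ$ and $|a_i|\leqslant M$. We identify a hyperplane with its equation up to scalars. A \emph{flat} is a nonempty intersection of one or more members of $\ms A$.

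Let $\beta:B\to\PP^m$ be the blowup of the product of the ideals $\ms I_Z$ of all flats $Z$. This is the maximal wonderful model of $\ms A$, and it can also be obtained by blowing up the strict transforms of the flats in order of dimension; see \cite{DP} and \cite[Theorems 1.2 and 1.3]{Li}. It has the following properties.
\begin{itemize}
\item $B$ is smooth, and the preimage of the arrangement is a simple normal crossings divisor $E=\sum_ZE_Z$, with $\beta(E_Z)=Z$.
\item $E_Z$ and $E_{Z'}$ are disjoint unless one of $Z,Z'$ contains the other.
\item $\ms I_Z\OO_B=\OO_B(-\sum_{Z'\subset Z}E_{Z'})$ and $K_B=\beta^*K_{\PP^m}+\sum(\codim Z-1)E_Z$.
\end{itemize}
Put $L=\beta^*\OO(1)$.

\begin{Lemma}\label{lem:rigid}
We have $\HH^1(B,T_B(-\log E))=0$.
\end{Lemma}

\begin{proof}
We show that every deformation $(B_A,(E_{Z,A}))$ over $A=\CC[\epsilon]/(\epsilon^2)$ is trivial. The sheaves $\OO_B$ and $L$ have no higher cohomology. So $L$ has a unique lift $L_A$, and $\HH^0(L_A)$ is a free module lifting the space of linear forms. For $\ell\in\ms A$, the divisor $\sum_{Z\subset V(\ell)}E_{Z,A}$ is cut out by a lift $\ell_A\in\HH^0(L_A)$ of $\ell$.

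Suppose that $\ell\in\ms A$ lies in the span of independent forms $\ell_1,\dots,\ell_r\in\ms A$. We claim that $\ell_A$ lies in the span of the $\ell_{i,A}$. This is clear if $r=m+1$. Otherwise the $\ell_i$ cut out a flat $Z$. Complete the $\ell_{i,A}$ to a basis of $\HH^0(L_A)$. The added sections have linearly independent restrictions to $E_Z$, so by flatness they have $A$-linearly independent restrictions to $E_{Z,A}$. Since $\ell_A$ and the $\ell_{i,A}$ vanish on $E_{Z,A}$, the claim follows.

Put $\sigma=\sum x_i$, and scale the $x_{i,A}$ so that $\sigma_A=\sum x_{i,A}$. Use them as coordinates, and call $\ell$ \emph{constant} if $\ell_A$ is a unit multiple of $\ell$ in these coordinates. By the claim, $\ell$ is constant whenever $\langle\ell\rangle$ is an intersection of subspaces spanned by constant forms. For distinct $i,j,k$ we have
\begin{align*}
\langle x_i+x_j\rangle&=\langle x_i,x_j\rangle\cap\langle\sigma,\ x_l\ (l\neq i,j)\rangle,\\
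\langle x_i-x_j\rangle&=\langle x_i,x_j\rangle\cap\langle x_i+x_k,\ x_j+x_k\rangle,\\
\langle x_k+ax_i+bx_j\rangle&=\langle x_k+ax_i,\ x_j\rangle\cap\langle x_k+bx_j,\ x_i\rangle,\\
\langle x_k+(a+b)x_i\rangle&=\langle x_k,x_i\rangle\cap\langle x_k+ax_i+bx_j,\ x_i-x_j\rangle,\\
\langle ax_i+bx_j\rangle&=\langle x_i,x_j\rangle\cap\langle x_k+ax_i+bx_j,\ x_k\rangle.
\end{align*}
The first four identities, with $b=\pm1$, show by induction that $x_k+ax_i$ is constant for $|a|\leqslant M$. The third and fifth then handle all forms with two terms. If $\ell$ has at least three terms, two of which are $a_ix_i$ and $a_jx_j$, then
\[
\langle\ell\rangle=\langle\ell-a_ix_i,\ x_i\rangle\cap\langle\ell-a_jx_j,\ x_j\rangle.
\]
By induction on the number of terms, every member of $\ms A$ is constant.

The coordinates define a map $B_A\to\PP^m_A$. By Nakayama's lemma, it pulls $\ms I_Z$ back to the invertible ideal of $\sum_{Z'\subset Z}E_{Z',A}$. It therefore lifts to a map $B_A\to B\times\Spec A$, which is an isomorphism because its reduction is. This isomorphism matches the sums $\sum_{Z'\subset Z}E_{Z'}$ for all $Z$, and hence matches the individual divisors.
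\end{proof}

\begin{Lemma}\label{lem:ample}
There are rational numbers $b_Z\in(3/4,1)$ such that $K_B+\sum b_ZE_Z$ is ample.
\end{Lemma}

\begin{proof}
A basis $\ell_0,\dots,\ell_m\in\ms A$ of the linear forms gives a section $\bigwedge_{i\geqslant1}\mathrm d\log(\ell_i/\ell_0)$ of $K_B+E$. Up to a scalar it is $\Omega/(\ell_0\cdots\ell_m)$, where $\Omega$ generates $\omega_{\PP^m}(m+1)$. As a section of $K_B+E$, its divisor is
\[
\sum_Z\bigl(\codim Z-\#\{i:\ell_i|_Z=0\}\bigr)E_Z.
\]
Given $y\in B$, the flats $Z$ with $y\in E_Z$ form a chain. Call a basis \emph{adapted} if it contains a basis of the forms vanishing on each of these flats. Adapted bases exist, and their sections do not vanish at $y$. Thus $K_B+E$ is globally generated.

Let $C\subset B$ be an integral curve with $(K_B+E)\cdot C=0$, and let $y$ be a general point of $C$. Let $Z$ be the smallest flat in the chain of $y$, or $\PP^m$ if the chain is empty. Choose an adapted basis whose members not vanishing on $Z$ are coordinates $x_{i_0},\dots,x_{i_r}$. None of these vanishes at $y$. For $j\geqslant1$, replacing $x_{i_0}$ by $x_{i_0}+x_{i_j}$ gives another adapted basis. The ratio of the two sections is constant on $C$, so $x_{i_j}/x_{i_0}$ is constant on $C$. As $\beta(C)\subset Z$, it follows that $\beta(C)$ is a point.

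Hence $\beta$ factors through the Stein factorization of the morphism defined by $K_B+E$, and so $t(K_B+E)-L$ is nef for all large $t$. By the description of $B$ as a blowup, there are positive rational numbers $g_Z$ such that $L-\sum g_ZE_Z$ is ample. Adding the two classes, we may take $b_Z=1-g_Z/t$ with $t$ large.
\end{proof}

\subsection{The construction}\label{ssec:construction}

We keep the notation of \S\ref{ssec:bundle}. View quadrics on $\PP(W)$ as symmetric bilinear forms. Let $\Lambda\subset W\otimes W$ be the space of symmetric tensors annihilated by all quadrics containing $T$. By \eqref{eq:embedding}, for a $\QQ$-algebra $R$ and a unimodular vector $\alpha\in R\otimes W$ we have
\begin{equation}\label{eq:rankone}
[\alpha]\in T(R)\quad\Longleftrightarrow\quad\alpha\otimes\alpha\in R\otimes\Lambda.
\end{equation}

Let $U=\PP^{3N}$, with space of linear forms $V=\langle u_0,\dots,u_{3N}\rangle$ and dual basis $e_0,\dots,e_{3N}$. We call the $3N+2$ hyperplanes $u_i=0$ and $\sum u_i=0$ the \emph{frame}. Let $\Sigma$ be the set consisting of the vectors $e_i$ for $i\geqslant0$ and $e_i-e_0$ for $i\geqslant1$. Each $v\in\Sigma$ defines a point of $U$ which is the transverse intersection of $3N$ frame hyperplanes.

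Choose a general linear inclusion $W\subset V$ over $\QQ$. It has two properties.
\begin{enumerate}
\item[(a)] No nonzero element of $W_{\CC}$ lies in the span of $2N$ of the frame forms.
\item[(b)] For each $v\in\Sigma$ there is a point $[\alpha]\in T(\CC)$ with $\alpha(v)\neq0$.
\end{enumerate}

Put $V'=W\oplus\Lambda^{\oplus(3N+1)}$, and let $\PP^m$ be the projective space whose linear forms are $V'$. For $\lambda\in\Lambda$ and $0\leqslant i\leqslant3N$, let $\lambda^{(i)}\in V'$ be $\lambda$ placed in the $i$th copy of $\Lambda$. Define a bilinear form on $U\times\PP^m$ by
\[
\Psi_\lambda=\lambda+\sum_iu_i\otimes\lambda^{(i)}\in V\otimes V'.
\]
For $v\in\Sigma$, let $\Lambda_v=\{\Psi_\lambda(v):\lambda\in\Lambda\}\subset V'$.

\begin{Lemma}\label{lem:linear}
If $\Psi\in V\otimes V'$ satisfies $\Psi(v)\in\Lambda_v$ for all $v\in\Sigma$, then $\Psi=\Psi_\lambda$ for a unique $\lambda\in\Lambda$. The same holds after tensoring with any $\QQ$-vector space.
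\end{Lemma}

\begin{proof}
Write $\Psi(v)=\Psi_{\lambda_v}(v)$. In the identity $\Psi(e_i-e_0)=\Psi(e_i)-\Psi(e_0)$, compare the components in the $i$th and $0$th copies of $\Lambda$. This gives $\lambda_{e_i}=\lambda_{e_i-e_0}=\lambda_{e_0}$. So $\Psi$ and $\Psi_{\lambda_{e_0}}$ agree on a basis.
\end{proof}

Let $Z_v\subset\PP^m$ be the zero locus of $\Lambda_v$, and let $Z_*$ be the zero locus of $\Lambda^{\oplus(3N+1)}$. The space of linear forms on $Z_*$ is $W$, and $\Psi_\lambda$ restricts to $\lambda$ on $U\times Z_*$. We have $Z_v\not\subset Z_*$ for dimension reasons, and $Z_*\not\subset Z_v$ by (b).

Fix a basis of $V'$ and choose $M$ so large that $Z_*$ and all the $Z_v$ are flats. Form $B$ as in \S\ref{ssec:arrangement}, and let $E_*$ and $E_v$ be the divisors corresponding to these flats. Then $E_*\cap E_v=\emptyset$.

Let $(P,\varphi)$ be an object of $\ms H$. The map $\varphi$ is given by a nowhere vanishing section $\alpha$ of $\varphi^*\OO_T(1)\otimes W$. Put
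\[
Y_0=P\times U\times B.
\]
We mark on $Y_0$ the pullbacks of the frame hyperplanes, the pullbacks of all the $E_Z$, and the two divisors
\[
H=\{\alpha=0\},\qquad Q=\{\Psi_{\alpha\otimes\alpha}=0\}.
\]
Here $\alpha$ is viewed as a family of linear forms on $U$. On the fibers, $H$ and $Q$ have classes $\OO(d,1)$ and $\OO(2d,1)\boxtimes L$. Call these marked divisors $D_{0,i}$.

Consider the \emph{centers}
\[
C_v=P\times\{v\}\times E_v\quad(v\in\Sigma),\qquad C_*=H\cap(P\times U\times E_*).
\]
They are pairwise disjoint, smooth over the base, and contained in $Q$. Each is a transverse intersection of marked divisors. For $C_v$ these are $E_v$ and $3N$ frame hyperplanes, and for $C_*$ they are $E_*$ and $H$. For a center $C$, let $I(C)$ be the set of indices of these divisors together with the index of $Q$.

Let $\pi:Y\to Y_0$ be the blowup of all the centers, with exceptional divisors $R_C$. We mark on $Y$ the divisors $R_C$ and
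\[
D_i=\pi^*D_{0,i}-\sum_{C:\ i\in I(C)}R_C.
\]
The construction commutes with base change, and so defines a morphism $\ms H\to\ms N$.

\subsection{Isomorphisms and deformations}

\begin{Proposition}\label{prop:markedtight}
The morphism $\ms H\to\ms N$ is tight.
\end{Proposition}

\begin{proof}
Let $(P,\varphi)$ and $(P',\varphi')$ be objects over an Artin ring $A$, and consider an isomorphism $Y\to Y'$ of the associated marked varieties. Choose an ample divisor on $B$ supported on $E$. Its sum with $H$ is ample on $Y_0$, and the pullback of this sum to $Y$ is a fixed combination of marked divisors. Taking section rings, we see that the isomorphism descends to an isomorphism $g:Y_0\to Y_0'$ of marked varieties.

Since $g$ preserves each frame hyperplane, it multiplies $u_0,\dots,u_{3N}$ and their sum by units of $A$. These units must be equal, so $g$ commutes with the projections to $U$. The arrangement $\ms A$ also contains a frame, so $g$ commutes with the maps to $\PP^m$, and therefore with the maps to $B$. Thus $g$ is a morphism $(U\times B)_A\to\operatorname{Isom}(P,P')$. The target is affine, so $g$ comes from a single isomorphism $P\to P'$. This isomorphism carries $\varphi$ to $\varphi'$, because $g$ preserves $H$. We have proved full faithfulness on $A$-points.

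Now let $(P,\varphi)\in\ms H(\CC)$, and let $Y_A$ be a deformation of the marked variety $Y$. By Lemma \ref{lem:blowup}, $Y_A$ is the blowup of a deformation $Y_{0,A}$ along deformations $C_A$ of the centers, and the marked divisors $R_{C,A}$ are the exceptional divisors.

The varieties $Y_0$ and $Y$ are smooth and rational, so line bundles on them lift uniquely to any deformation. As $\pi_*\OO_{Y_A}=\OO_{Y_{0,A}}$, it follows that
\[
D_{i,A}+\sum_{C:\ i\in I(C)}R_{C,A}
\]
is the pullback of a deformation $D_{0,i,A}$ of $D_{0,i}$. This deformation contains $C_A$ whenever $i\in I(C)$.

Frames are rigid. By Lemma \ref{lem:rigid} and the K\"unneth formula, $Y_0$ is therefore rigid when marked only by the divisors coming from $U$ and $B$. We may thus assume that $Y_{0,A}=P_A\times U\times B$, with these divisors constant. Then $H_A$ and $Q_A$ are defined by elements
\[
\alpha_A\in\HH^0(P_A,\OO(d))\otimes V,\qquad\Psi\in\HH^0(P_A,\OO(2d))\otimes V\otimes V'
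\]
lifting $\alpha$ and $\Psi_{\alpha\otimes\alpha}$. Each $C_A$ is flat, lies in the intersection of the deformed divisors which cut out $C$, and has the same reduction as that intersection. So it equals the intersection:
\[
C_{v,A}=P_A\times\{v\}\times E_v,\qquad C_{*,A}=H_A\cap(P_A\times U\times E_*).
\]

The inclusions $C_{v,A}\subset Q_A$ and Lemma \ref{lem:linear} give $\Psi=\Psi_\lambda$ for some $\lambda\in\HH^0(P_A,\OO(2d))\otimes\Lambda$. Work on an affine open $\Spec R\subset P_A$ on which $\OO(1)$ is trivial. The inclusion $C_{*,A}\subset Q_A$ says that $\lambda$, viewed as a $W$-valued linear form on $U_R$, vanishes on the hyperplane $\alpha_A=0$. Hence
\[
\lambda=\alpha_A\otimes\alpha'\qquad\text{for some }\alpha'\in R\otimes W.
\]
The vector $\alpha'$ reduces to $\alpha$, so it is unimodular. Since $\lambda$ is symmetric, $\alpha_A$ is a unit multiple of $\alpha'$. Thus $\alpha_A\in R\otimes W$, and $\lambda$ is a unit multiple of $\alpha_A\otimes\alpha_A$. By \eqref{eq:rankone}, $\alpha_A$ defines a morphism $\varphi_A:P_A\to T$. The deformation $Y_A$ is the marked variety associated to $(P_A,\varphi_A)$.
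\end{proof}

\subsection{The weights}

\begin{proof}[Proof of Theorem \ref{thm:marked}]
By Propositions \ref{prop:maps} and \ref{prop:markedtight}, the composition $\ms X\to\ms H\to\ms N$ is tight. It remains to choose weights. On $Y_0$ we give the frame hyperplanes weight $1-\frac1{4N}$, the divisor $E_Z$ the weight $b_Z$ of Lemma \ref{lem:ample}, the divisor $H$ weight $\frac12$, and $Q$ a small weight $\eta\geqslant0$. Let $\Delta_0=\sum c_iD_{0,i}$ be the resulting boundary.

When $\eta=0$, the class $K_{Y_0}+\Delta_0$ is the sum of an ample class from $B$ and a class on $P\times U$ of bidegree
\[
\Bigl(\frac d2-n-1,\ \ \frac32-\frac{3N+2}{4N}\Bigr).
\]
Both entries are positive. As $Q$ is nef, $K_{Y_0}+\Delta_0$ is ample for every $\eta\geqslant0$.

We check that $(Y_0,\Delta_0)$ is klt when $\eta=0$. A weighted hyperplane arrangement is klt if the total weight of the hyperplanes containing each flat is less than the codimension of the flat, as one sees on its wonderful model. Apply this to the frame together with one hyperplane $\alpha=0$, where $0\neq\alpha\in W_{\CC}$. Consider a flat lying on exactly $k$ frame hyperplanes. The inequality is clear unless the flat has codimension $k$ and lies in $\alpha=0$. In that case $k>2N$ by (a), and so
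\[
k\Bigl(1-\frac1{4N}\Bigr)+\frac12<k.
\]
The pair on $P\times U$ is therefore klt on every fiber over $P$, and hence is klt by inversion of adjunction \cite[\S9.5]{La}. Its product with $(B,\sum b_ZE_Z)$ is again klt. By openness and the quasi-compactness of $\ms X$, we may fix a rational $\eta>0$ for which $(Y_0,\Delta_0)$ is klt at every point of $\ms X$.

On the blowup we have
\[
\pi^*(K_{Y_0}+\Delta_0)=K_Y+\sum c_iD_i+\sum_Cr_CR_C,\qquad r_C=1-\codim C+\sum_{i\in I(C)}c_i.
\]
Explicitly, $r_{C_v}=b_{Z_v}-\frac34+\eta$ and $r_{C_*}=b_{Z_*}-\frac12+\eta$. These numbers are positive. The boundary on the right is thus effective and klt, and in particular $r_C<1$.

Give $R_C$ the weight $r_C-\delta$, for a small rational $\delta>0$. The pair remains klt. Its log canonical class is $\pi^*(K_{Y_0}+\Delta_0)-\delta\sum R_C$, which is ample for small $\delta$. By quasi-compactness, one $\delta$ works on all of $\ms X$.
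\end{proof}

\section{Removing the boundary}\label{sec:boundary}

The goal of this section is to prove the following result, which does not use the particular marked varieties constructed above.

\begin{Theorem}\label{thm:boundary}
Let $\ms X$ be a Deligne--Mumford stack of finite type over $\QQ$, and let $\ms X\to\ms N$ be a tight morphism whose family is $c$-stable. Then there is a tight morphism $\ms X\to\ms M$ whose family has normal klt fibers.
\end{Theorem}

For each marked divisor we construct a fibration which is trivial away from that divisor and degenerates along it. The stable variety is the fiber product of these fibrations.

\subsection{A degeneration of a rigid variety}\label{ssec:degeneration}

Fix integers $p>q\geqslant4$, and put $e=p+q+1$. On $\PP^{e-2}$ take coordinates $x_1,\dots,x_p,y_1,\dots,y_q$. Consider the family of hypersurfaces over $\Aone$ with fibers
\[
F_\tau:\qquad x_1^e+\dots+x_p^e=\tau\,(y_1^e+\dots+y_q^e).
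\]
Each $F_\tau$ is integral, with $\omega_{F_\tau}\cong\OO(1)$. It is smooth if $\tau\neq0$, and the singular locus of $F_0$ has codimension $p-1\geqslant3$. Put
\[
\widehat\Gamma=(\mu_e\wr S_p)\times(\mu_e\wr S_q),\qquad\Gamma=\widehat\Gamma/\mu_e\subset\PGL_{e-1}.
\]
The group $\Gamma\times S_3$ acts on $F_\tau^3$, with $\Gamma$ acting diagonally and $S_3$ permuting the factors. Since $\Gamma$ acts faithfully on $F_\tau$ and $\dim F_\tau\geqslant3$, this action is free outside a subset of codimension at least $3$. Let $\Phi\to\Aone$ be the quotient family. It is flat and projective, with fibers
\[
\Phi_\tau=F_\tau^3/(\Gamma\times S_3).
\]

Let $a\in\Gm$ act by $(x,y,\tau)\mapsto(ax,y,a^e\tau)$, simultaneously on the three factors. This action descends to $\Phi$, where $\mu_e$ acts trivially because it acts through $\Gamma$. We obtain an action of $\Gm/\mu_e\cong\Gm$ on $\Phi$ for which $\tau$ has weight one. In other words, $\Phi$ is a family over $[\Aone/\Gm]$.

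\begin{Lemma}\label{lem:noauts}
Over $\CC$, the variety $\Phi_1$ has Picard number one. A product of such varieties with pairwise distinct values of $e$ has no nontrivial automorphisms.
\end{Lemma}

\begin{proof}
By the Lefschetz theorems, $F_1$ is simply connected and $\operatorname{Pic}(F_1^3)=\ZZ^3$. The $S_3$-invariants have rank one, which gives the first claim.

Consider a product of normal projective varieties, each with Picard number one and $\HH^1(\OO)=0$. The extremal rays of its nef cone define the projections. So every automorphism is a product of isomorphisms between factors. Distinct values of $e$ give distinct dimensions, so it is enough to show that $\Aut(\Phi_1)=1$. The same observation gives $\Aut(F_1^3)=\Aut(F_1)\wr S_3$.

By purity of the branch locus, the preimage in $F_1^3$ of the smooth locus of $\Phi_1$ is the free locus. The free locus is simply connected, so it is the universal cover. An automorphism of $\Phi_1$ therefore lifts to it, and by normalization to an automorphism of $F_1^3$ which normalizes $\Gamma\times S_3$.

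After multiplying by a permutation, we may write the lift as $(h_1,h_2,h_3)$. It conjugates the transposition $(12)$ to $(h_1h_2^{-1},h_2h_1^{-1},1)\cdot(12)$. As this lies in $\Gamma\times S_3$, we get $h_1=h_2$. Similarly $h_2=h_3$, and the common value $h$ normalizes $\Gamma$. Now $h$ is linear and preserves the Hessian of the equation of $F_1$, so it is a monomial matrix. Because it normalizes $\Gamma$ and $p\neq q$, it preserves the two sets of coordinates. The equation then shows that $h\in\Gamma$.
\end{proof}

\subsection{The construction and its stability}

Consider the family of marked varieties in Theorem \ref{thm:boundary}. At each point of $\ms X$, the set of weights giving stability is open and convex. Applying openness on the base to the vertices of a small cube around $c$, and using quasi-compactness, we find a neighborhood of $c$ on which the whole family is stable. Choose integers $p_i>q_i\geqslant4$ for $1\leqslant i\leqslant s$, and put $e_i=p_i+q_i+1$, so that
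\begin{enumerate}
\item[(i)] the family is $c'$-stable whenever $3q_i/e_i\leqslant c_i'\leqslant3(q_i+1)/e_i$ for all $i$, and
\item[(ii)] the $e_i$ are distinct, and $3(e_i-3)$ exceeds the dimension of every member of the family.
\end{enumerate}
For this it is enough to take the $e_i$ distinct and large, with $q_i=\lfloor c_ie_i/3\rfloor$. Let $\Phi^{(i)}$ and $\Gamma_i$ be the corresponding objects of \S\ref{ssec:degeneration}, and put $G=\prod_i(\Gamma_i\times S_3)$.

Let $(Y,D)$ be a marked variety over $S$. Each $D_i$ defines a morphism $Y\to[\Aone/\Gm]$, along which we pull back $\Phi^{(i)}$. Let
\[
h:X=X(Y,D)\longrightarrow Y
\]
be the fiber product of these $s$ pullbacks. It is flat and projective, with geometrically integral fibers. Over the complement of the $D_i$ it is canonically the trivial family with fiber $\prod_i\Phi_1^{(i)}$.

Here is a local description. Let $O\subset Y$ be an affine open on which each $D_i$ has an equation $\tau_i$. Then $h^{-1}(O)$ is
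\[
X(O,\tau)=\widetilde X(O,\tau)/G,\qquad\widetilde X(O,\tau)\subset O\times\prod_i(\PP^{e_i-2})^3,
\]
where $\widetilde X(O,\tau)$ is the complete intersection with fibers $\prod_i(F^{(i)}_{\tau_i})^3$. The descriptions for $\tau_i$ and for a unit multiple $u_i\tau_i$ are identified by the action of $u_i\in\Gm(O)$ on $\Phi^{(i)}$.

\begin{Proposition}\label{prop:stable}
If $(Y,D)$ is a marked variety over $S$ satisfying \textup{(i)}, then $X\to S$ is a family of stable varieties with normal klt fibers.
\end{Proposition}

\begin{proof}
The morphism $\widetilde X=\widetilde X(O,\tau)\to S$ is flat and Gorenstein. Outside a closed subset of fiberwise codimension at least $3$, it is smooth and $G$ acts freely. So the fibers of $\widetilde X$ and $X$ over $S$ are normal, and $\omega_{X/S}^{[j]}$ is the sheaf of $G$-invariants in the pushforward of $\omega_{\widetilde X/S}^{\otimes j}$. In characteristic zero this sheaf is flat and commutes with base change, and it is invertible for sufficiently divisible $j$. We may now assume that $S=\Spec\CC$.

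We show that $X$ is klt. It suffices to treat $\widetilde X$, since $\widetilde X\to X(O,\tau)$ is \'etale in codimension one \cite[Proposition 5.20]{KM}. A normal Gorenstein variety is klt if and only if local generators of its canonical sheaf are locally square integrable.

The relative dualizing sheaf of the family $F_\tau$ is generated by the residues of
\[
\frac{w\,\Omega}{\sum x_l^e-\tau\sum y_l^e},
\]
where $w$ is a coordinate and $\Omega$ is the standard generator of $\omega_{\PP^{e-2}}(e-1)$. For $\tau\neq0$, the substitution $x=\theta x'$ with $\theta^e=\tau$ identifies $F_\tau$ with $F_1$. It turns the residue into a fixed holomorphic form on $F_1$, multiplied by $\theta^{p-e}=\theta^{-q-1}$ if $w=y_l$ and by $\theta^{-q}$ if $w=x_l$.

Near any point, $\omega_{\widetilde X}$ is generated by the product of a volume form on $O$ with $3s$ such residues. The squared norm of this generator, integrated over the fibers of $\widetilde X\to O$, is therefore locally bounded by a constant times
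\[
\prod_i|\tau_i|^{-6(q_i+1)/e_i}.
\]
By (i) the pair $(Y,\sum\frac{3(q_i+1)}{e_i}D_i)$ is klt, so this function is locally integrable. Fubini's theorem shows that $\widetilde X$ is klt.

It remains to show that $K_X$ is ample. Choose a finite surjection $Y'\to Y$ on which each $\OO(D_i)$ becomes $L_i^{\otimes e_i}$ for a line bundle $L_i$ \cite[Theorem 4.1.10]{La}. The equation of $F^{(i)}_{\tau_i}$ then defines a global hypersurface in $\PP(L_i^{\oplus p_i}\oplus\OO^{\oplus q_i})$. Its class is $e_i(\xi+L_i)$, where $\xi=\OO(1)$. By adjunction, its relative canonical class is
\[
e_i(\xi+L_i)-(p_i+q_i)\xi-p_iL_i=\xi+(q_i+1)L_i.
\]
Let $X'$ be the fiber product over $Y'$ of three copies of each of these hypersurfaces. The map $X'\to X$ is finite and surjective, and it pulls $K_X$ back to
\[
\sum_{i}\sum_{j=1}^3\xi_{ij}+K_Y|_{Y'}+\sum_i3(q_i+1)L_i.
\]
Consider this class on the ambient fiber product of projective bundles. It is relatively very ample, and its pushforward to $Y'$ is a direct sum of line bundles of the form
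\[
K_Y|_{Y'}+\sum_in_iL_i,\qquad3q_i\leqslant n_i\leqslant3(q_i+1).
\]
These are ample by (i). So the class is ample, and hence $K_X$ is ample.
\end{proof}

\subsection{Isomorphisms}

\begin{Proposition}\label{prop:isom}
Let $(Y,D)$ and $(Y',D')$ be marked varieties over $\CC$ of dimension less than every $3(e_i-3)$. Each isomorphism $\theta:X(Y,D)\to X(Y',D')$ is induced by a unique isomorphism of marked varieties.
\end{Proposition}

\begin{proof}
The variety $\Phi_1^{(i)}$ has Picard number one and dimension greater than $\dim Y'$, so every morphism from it to $Y'$ is constant. Thus $h'\circ\theta$ contracts a general fiber of $h$. By the rigidity lemma \cite[Lemma 1.6]{KM} it contracts all fibers, and so it factors through $h$. Applying the same argument to $\theta^{-1}$, we obtain an isomorphism $g:Y\to Y'$ with $h'\circ\theta=g\circ h$. By Lemma \ref{lem:noauts}, we have $\theta=g\times\mathrm{id}$ over a dense open subset of $Y$. It remains to show that $g^*D_i'=D_i$.

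On $(\PP^{e_i-2})^3$ consider the invariant rational function
\[
\rho_i=\sum_{j=1}^3\frac{\sum_l(x_l^{(j)})^{2e_i}}{\sum_l(y_l^{(j)})^{2e_i}},
\]
where the superscript indicates the factor. It is defined and nonzero at the generic point of every $F_\tau^3$, including $F_0^3$. It has weight two for the action of $\Gm$ on $\Phi^{(i)}$. Hence $\rho_i/\tau_i^2$ is a well defined rational function on $X$, and under the canonical trivialization it is pulled back from a fixed function on $\Phi_1^{(i)}$. It is therefore preserved by $\theta$.

For a prime divisor $Z\subset Y$, the divisor $h^*Z$ is prime, and the order of $\rho_i/\tau_i^2$ along it is $-2\operatorname{mult}_ZD_i$. It follows that $g^*D_i'=D_i$.
\end{proof}

\subsection{Deformations}

We first treat the local situation.

\begin{Lemma}\label{lem:local}
Let $O$ be a smooth affine complex variety, let $\tau_1,\dots,\tau_s$ be nonzero functions on it, and let $O_A$ be a deformation of $O$.
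\begin{enumerate}
\item Let $X_A$ be a deformation of $X(O,\tau)$ with a morphism to $O_A$ lifting $h$. Then $X_A$ is isomorphic over $O_A$, as a deformation, to $X(O_A,\tau_A)$ for some lifts $\tau_{i,A}$ of the $\tau_i$.
\item Let $\tau_A$ and $\tau_A'$ be two systems of lifts. Every isomorphism of deformations $X(O_A,\tau_A)\to X(O_A,\tau_A')$ over $O_A$ is given by the action of units $u_i$ with $\tau'_{i,A}=u_i\tau_{i,A}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\iota:\widetilde X^\circ\to\widetilde X$ be the inclusion of the free locus of $G$. The \'etale $G$-cover $\widetilde X^\circ\to\widetilde X^\circ/G$ lifts uniquely over the corresponding open subscheme of $X_A$. The variety $\widetilde X$ is Cohen--Macaulay, and the complement of $\widetilde X^\circ$ has codimension at least $3$. So $\iota_*\OO=\OO$ and $R^1\iota_*\OO=0$.

By Lemma \ref{lem:pushforward}, the lifted cover extends to a $G$-equivariant deformation $\widetilde X_A$ of $\widetilde X$. We have $\widetilde X_A/G=X_A$, since both structure sheaves are pushed forward from the free locus. This construction is functorial for isomorphisms of deformations.

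Let $\OO_{ij}(1)$ be the hyperplane bundle of the $j$th copy of $\PP^{e_i-2}$. The fibers of $\widetilde X\to O$ are products of hypersurfaces of dimension at least $3$, so
\[
\HH^2(\widetilde X,\OO)=0,\qquad\HH^1(\widetilde X,\OO_{ij}(k))=0\quad\text{for }k\geqslant0.
\]
Thus each $\OO_{ij}(1)$ lifts uniquely to $\widetilde X_A$, and the sections of its powers form flat $A$-modules lifting the sections on $\widetilde X$. We obtain an embedding
\[
\widetilde X_A\subset O_A\times\prod_i(\PP^{e_i-2})^3.
\]
By uniqueness of the lifted line bundles, the action of $G$ extends to the ambient space. The automorphism group of the product of projective spaces is smooth, and $\HH^1(G,-)$ vanishes on $\CC[G]$-modules. After a change of coordinates reducing to the identity, we may therefore assume that $G$ acts in the standard way.

For each $(i,j)$, the forms of degree $e_i$ vanishing on $\widetilde X_A$ are the kernel of a surjection of flat $A$-modules. The reduction of this kernel is generated by the equation of $F^{(i)}_{\tau_i}$. Lift that equation to the kernel and average it over $\widehat\Gamma_i$. The invariant forms of degree $e_i$ are spanned by $\sum x_l^{e_i}$ and $\sum y_l^{e_i}$. So the kernel is generated by a form
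\[
\sum x_l^{e_i}-\tau_{i,A}\sum y_l^{e_i},
\]
and the action of $S_3$ shows that $\tau_{i,A}$ does not depend on $j$. Thus $\widetilde X_A\subset\widetilde X(O_A,\tau_A)$. Both schemes are flat with the same reduction, so they are equal. This proves (1).

An isomorphism as in (2) lifts to a $G$-equivariant isomorphism $\widetilde X(O_A,\tau_A)\to\widetilde X(O_A,\tau_A')$ reducing to the identity. It preserves the bundles $\OO_{ij}(1)$, so it is given by elements $g_{ij}\in\PGL_{e_i-1}(O_A)$ reducing to $1$. By equivariance, $g_{ij}$ is independent of $j$ and centralizes $\Gamma_i$.

The $x$-coordinates and the $y$-coordinates span non-isomorphic irreducible representations of $\widehat\Gamma_i$. By Schur's lemma, the identity component of the centralizer of $\Gamma_i$ consists of the maps $(x,y)\mapsto(ax,y)$. So $g_{ij}$ has this form for a unit $a_i$, and (2) holds with $u_i=a_i^{e_i}$.
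\end{proof}

\begin{Proposition}\label{prop:def}
Let $(Y,D)$ be a marked variety over $\CC$. For every Artin ring $A$, the construction gives a bijection from deformations of $(Y,D)$ over $A$ to flat deformations of $X(Y,D)$ over $A$, both taken up to isomorphism.
\end{Proposition}

\begin{proof}
Let $X_A$ be a deformation of $X$. Taking invariants on $\widetilde X$ shows that $h_*\OO_X=\OO_Y$ and $R^1h_*\OO_X=0$. By Lemma \ref{lem:pushforward}, we obtain a canonical deformation $Y_A$ and a morphism $X_A\to Y_A$.

By Lemma \ref{lem:local}(1), locally on $Y_A$ there are lifts $D_{i,A}$ of the $D_i$ and an isomorphism of deformations $X_A\cong X(Y_A,D_A)$. By Lemma \ref{lem:local}(2), both the lifts and the isomorphism are unique, so they glue. This proves surjectivity.

An isomorphism of deformations $X(Y_A,D_A)\to X(Y_A',D_A')$ induces an isomorphism $Y_A\to Y_A'$ by pushing forward structure sheaves. It carries $D_A$ to $D_A'$ by Lemma \ref{lem:local}(2). This proves injectivity.
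\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:boundary}]
By Proposition \ref{prop:stable}, the construction defines a morphism $\ms X\to\ms M$. It is fully faithful on $\CC$-points by Proposition \ref{prop:isom} and the tightness of $\ms X\to\ms N$. By Proposition \ref{prop:def}, it identifies $\Def_z(A)$ with the set of all flat deformations of the fiber $X_z$. In particular all these deformations are families of stable varieties, so this set is also the set of deformations of $X_z$ in $\ms M$.
\end{proof}

\section{Proofs of main results}\label{sec:proofs}

\subsection{Global Murphy's Law}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A connected component of $\ms M$ is open and closed in some $\ms M_{n,v}$. It is therefore a proper Deligne--Mumford stack with projective coarse space. For $j$ sufficiently large and divisible, $\omega^{[j]}$ is a very ample line bundle without higher cohomology on every fiber of the universal family. Its pushforward is a faithful vector bundle. So the component is projective.

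Conversely, let $\ms X$ be a connected projective Deligne--Mumford stack over $\QQ$. Theorems \ref{thm:marked} and \ref{thm:boundary} give a tight morphism $\ms X\to\ms M$ whose family has normal klt fibers. By Lemma \ref{lem:open} it is an open immersion. Its image is closed because $\ms X$ is proper and $\ms M$ is separated. Hence the image is a connected component.
\end{proof}

\subsection{Proofs of further results}

\begin{proof}[Proof of Corollary \ref{cor:complex}]
The components of $\ms M_{\CC}$ are the base changes of those of $\ms M_{\overline{\QQ}}$, which are projective. Conversely, a connected projective stack $\ms Y$ over $\overline{\QQ}$ descends, together with a faithful vector bundle, to a projective stack $\ms X$ over a number field. Viewed over $\QQ$, the stack $\ms X$ is connected and projective, so it is a component of $\ms M$. Since $\ms Y$ is a component of $\ms X\otimes_{\QQ}\overline{\QQ}$, it is a component of $\ms M_{\overline{\QQ}}$.
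\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gerbes}]
The gerbe $\ms G$ has a faithful vector bundle, namely the pushforward of the structure sheaf from a finite splitting field \cite[\S3]{BL}. Spread both out, to obtain a gerbe $\ms U$ with finite inertia and a faithful vector bundle over an integral affine variety over $\QQ$. Then $\ms U$ is a quotient stack.

By \cite[Theorem 5.3]{Kr}, a separated Deligne--Mumford quotient stack of finite type in characteristic zero with quasi-projective coarse space admits a locally closed immersion into a projective one. Apply Theorem \ref{thm:main} to the reduced closure of $\ms U$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:local}]
Embed $Z$ equivariantly as a closed subscheme of a representation $V$ of $G$, and let $\overline Z$ be its schematic closure in $\PP(V\oplus\overline{\QQ})$. The stack $[\overline Z/G]$ is projective. By the proof of Corollary \ref{cor:complex}, its connected component containing $z$ is a component of $\ms M_{\overline{\QQ}}$. Take $X$ to be the variety corresponding to $z$.
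\end{proof}

\appendix

\section{Deformations and open immersions}\label{sec:appendix}

The results of this appendix are standard. We state them in the forms used above and recall their proofs.

\begin{Lemma}\label{lem:open}
A tight morphism of separated Deligne--Mumford stacks locally of finite type over $\QQ$ is an open immersion.
\end{Lemma}

\begin{proof}
We may base change to $\CC$. The deformation functor at a closed point is prorepresented by the completed local ring of an \'etale chart. So the morphism is \'etale, and its diagonal is \'etale and representable. By full faithfulness, each fiber of the diagonal over a $\CC$-point has exactly one $\CC$-point. The diagonal is therefore an isomorphism. An \'etale monomorphism is an open immersion.
\end{proof}

The next lemma underlies both the extension theorem of \cite{Sc} and the blowing down of deformations in \cite{Wa}.

\begin{Lemma}\label{lem:pushforward}
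Let $h:X\to Y$ be a morphism of complex varieties, not necessarily proper, with $h_*\OO_X=\OO_Y$ and $R^1h_*\OO_X=0$. For a deformation $X_A$ of $X$, the ringed space $Y_A=(|Y|,h_*\OO_{X_A})$ is a deformation of $Y$, and $h$ lifts to a morphism $X_A\to Y_A$.
\end{Lemma}

\begin{proof}
Induction on length shows that $R^1h_*(\OO_{X_A}\otimes_AJ)=0$ for every finite $A$-module $J$. So the functor $J\mapsto h_*(\OO_{X_A}\otimes_AJ)$ is exact, and hence equals $h_*\OO_{X_A}\otimes_A-$. Thus $h_*\OO_{X_A}$ is flat over $A$ with reduction $\OO_Y$. It is an iterated square zero extension of $\OO_Y$ by coherent modules, so it defines a scheme.
\end{proof}

The last lemma is a form of the stability of blowups; see \cite{Ho}.

\begin{Lemma}\label{lem:blowup}
Let $\pi:Y\to Y_0$ be the blowup of a smooth projective complex variety along a smooth subscheme $C$, all of whose components have codimension at least $2$. Every deformation of $Y$ is the blowup of a deformation of the pair $(Y_0,C)$. Each exceptional divisor has exactly one deformation inside it.
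\end{Lemma}

\begin{proof}
Let $R$ be the exceptional locus. In the exact sequence
\[
0\to T_Y\to\pi^*T_{Y_0}\to\pi^*N_{C/Y_0}/\OO_R(R)\to0,
\]
the last term has derived pushforward $N_{C/Y_0}$. The derived pushforward of $T_Y$ is therefore the sheaf $\ker(T_{Y_0}\to N_{C/Y_0})$, whose cohomology controls the deformations of $(Y_0,C)$. So blowing up induces isomorphisms on tangent and obstruction spaces. It is thus a smooth morphism of deformation functors, and in particular is surjective. The last claim follows from $\HH^0(R,\OO_R(R))=0$.
\end{proof}

\end{document}
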